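\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\bR{{\mathbb R}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\bC{{\mathbb C}}
\newcommand\bQ{{\mathbb Q}}
\newcommand\bP{{\mathbb P}}
\newcommand\sD{{\mathcal D}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hgt}{ht}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\title[Common periodic points]{Common periodic points of automorphisms of hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that two automorphisms of positive entropy of a projective hyperk\"ahler manifold have a Zariski dense set of common periodic points if and only if they share an iterate or come from one and the same abelian variety.
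\end{abstract}

\maketitle

\section{Introduction}

Throughout, $X$ is a {\it projective hyperk\"ahler manifold} of dimension $m=2n$: it is smooth, projective over $\bC$ and simply connected, and its holomorphic $2$-forms are the multiples of a symplectic form $\sigma$. For $f\in\Aut X$, let $\Per(f)$ be the set of periodic points. We say that $f$ and $g$ {\it share an iterate} if $f^a=g^b$ for some non-zero integers $a,b$.

A subgroup $\Gamma\subset\Aut X$ is a {\it Kummer group} if there are an abelian variety $A$, a finite group $G$ of affine automorphisms of $A$ and a birational map $X\dashrightarrow A/G$ such that every element of $\Gamma$ is induced by an affine automorphism of $A$ normalizing $G$. Our main result is the following.

\begin{theorem}\label{main}
Let $f,g\in\Aut X$ be of positive entropy. Then $\Per(f)\cap\Per(g)$ is Zariski dense in $X$ if and only if $f$ and $g$ share an iterate or $\langle f,g\rangle$ is a Kummer group. In both cases, $\Per(f)$ and $\Per(g)$ coincide on a dense Zariski open set.
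\end{theorem}

\begin{corollary}\label{nodiv}
Let $f,g\in\Aut X$ be of positive entropy, and assume that $f$ has no periodic prime divisor. If $\Per(f)\cap\Per(g)$ is Zariski dense, then $f$ and $g$ share an iterate.
\end{corollary}

A subgroup of $\Aut X$ is {\it non-elementary} if it contains two elements of positive entropy that do not share an iterate.

\begin{corollary}\label{orbits}
A non-elementary subgroup of $\Aut X$ whose finite orbits are Zariski dense is a Kummer group.
\end{corollary}

These are statements of unlikely intersection, of the kind proved by Baker and DeMarco \cite{BD11} for rational functions and by Dujardin and Favre \cite{DF17} for polynomial automorphisms of the plane. For projective surfaces, Cantat and Dujardin raised the following problem (\cite{CD23} Question 1.18).

\begin{question}\label{qn}
Which pairs of automorphisms of positive entropy have Zariski dense common periodic points? Which pairs have the same measure of maximal entropy?
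\end{question}

Theorem \ref{main} answers the first question for hyperk\"ahler manifolds of every dimension. We do not treat the second one. The closest earlier result is \cite{CD24} Theorem B. It gives the conclusion of Corollary \ref{orbits} for surfaces, assuming that the group contains a parabolic element and is defined over a number field. In higher dimension, finite orbits of groups generated by translations along two Lagrangian fibrations are studied in \cite{DTA26}. We need neither parabolic elements nor a number field, and the points in Theorem \ref{main} are not assumed to have finite orbits under $\langle f,g\rangle$.

The proof has three steps. In Section 3 we show, by arithmetic equidistribution, that every linear relation among the eigenclasses of elements of $\langle f,g\rangle$ also holds among their Green currents. In Section 4 we show that such relations force the Lyapunov exponents to be as small as possible. In Section 5 we deduce that the volume is the measure of maximal entropy, so that a theorem of Jang \cite{Ja21} applies.

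\section{Green currents and the equilibrium measure}

Let $q$ be the Beauville--Bogomolov--Fujiki form, $\omega$ a K\"ahler form, and $\vol$ the probability measure proportional to $(\sigma\wedge\bar\sigma)^n$. Automorphisms of positive entropy are called {\it loxodromic}. Let $f$ be one, and let $\lambda=\lambda_f>1$ be its first dynamical degree. We use the following result of Oguiso.

\begin{theorem}[\cite{Og09}]\label{oguiso}
The dynamical degrees of $f$ are $d_k(f)=d_{2n-k}(f)=\lambda^k$ for $0\le k\le n$, and the topological entropy is $n\log\lambda$. The number $\lambda^{-1}$ is a Galois conjugate of $\lambda$.
\end{theorem}

The form $q$ is hyperbolic on $NS(X)_\bR$. There are non-zero nef classes $\theta_f^\pm$, unique up to scaling, with $f^*\theta^\pm_f=\lambda^{\pm1}\theta^\pm_f$. They are isotropic, and their sum is big. If $\xi\ne0$ is nef and not proportional to $\theta_f^-$, then $\lambda^{-j}(f^j)^*\xi$ converges to a positive multiple of $\theta^+_f$. The group $\Aut X$ acts discretely, with finite kernel, on the associated hyperbolic space. Hence two loxodromic automorphisms share an iterate as soon as they have one of the lines $\bR\theta^\pm$ in common.

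Let $\eta$ be a smooth form in $\theta_f^+$, and write $\lambda^{-1}f^*\eta=\eta+dd^c\varphi$. The {\it Green current} of $f$ is
\begin{equation}\label{green}
T_f^+=\eta+dd^cu,\qquad u=\sum_{i\ge0}\lambda^{-i}\varphi\circ f^i .
\end{equation}
It is positive, and $u$ is H\"older continuous. It is the only current with continuous potentials in $\theta_f^+$ that satisfies $f^*T=\lambda T$. Put $T_f^-=T^+_{f^{-1}}$, and let $\mu_f$ be the probability measure proportional to $(T_f^++T_f^-)^m$. It gives no mass to proper subvarieties.

By \cite{DS10}, \cite{DTD12} and \cite{DT08}, combined with Theorem \ref{oguiso} as in \cite{Ja21} Section 2, $\mu_f$ is ergodic, it is the unique measure of maximal entropy, and its complex Lyapunov exponents are $\pm\chi_1,\dots,\pm\chi_n$ with
$$\chi_f:=\chi_1\ge\cdots\ge\chi_n\ge\tfrac12\log\lambda .$$
The symmetry of the exponents holds because $f^*\sigma=c\sigma$ with $|c|=1$.

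\begin{theorem}[\cite{Ja21}]\label{jang}
If $\mu_f=\vol$, then $\langle f\rangle$ is a Kummer group.
\end{theorem}

We end this section with an estimate for holomorphic discs. By \cite{BCHM10} Theorem 3.9.1, $\theta^+_f+\theta_f^-$ is the pull-back of an ample class by a birational morphism $\pi:X\to Y$ onto a normal variety. Let $Z\subset X$ be the exceptional locus. Let $\omega_Y$ be a K\"ahler form in that ample class. We also regard $\omega_Y$ as a form on $X$, where it is positive definite off $Z$.

From a finite atlas we obtain, by translation, a chart centred at each $x\in X$ and containing the unit ball of $\bC^m$. We write $x+v$ for the point with coordinate $v$. If $u_x$ is a potential of $T_f^+$ in this chart, put
$$\rho_x(v)=\frac1{2\pi}\int_0^{2\pi}u_x(e^{it}v)\,dt-u_x(0).$$
This is a non-negative plurisubharmonic function of $v$. By Jensen's formula, its mean over the sphere $|v|=r$ is a constant multiple of
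\begin{equation}\label{jensen}
\int_0^r t^{1-2m}\,\|T_f^+\|(B(x,t))\,dt .
\end{equation}

\begin{lemma}\label{disc}
There are $\varepsilon_1,C_1,j_0>0$ with the following property. If $j\ge j_0$, $|v|<1$ and $\lambda^j\rho_x(v)\le\varepsilon_1$, then the derivative of $t\mapsto f^j(x+tv)$ has $\omega_Y$-norm at most $C_1$ for $|t|\le1/4$.
\end{lemma}

\begin{proof}
Write $S=T_f^++T_f^-=\omega_Y+dd^cw$. The continuous function $w$ is plurisubharmonic on the fibres of $\pi$, which are compact and connected, so it descends to $Y$. Since $(f^j)^*S=\lambda^jT_f^++\lambda^{-j}T_f^-$, Jensen's formula bounds the $S$-area of our disc over $|t|<1/2$ by $O(\lambda^j\rho_x(v)+\lambda^{-j})$.

If the lemma were false, we would get discs whose $S$-areas tend to $0$ and whose derivatives in $Y$ are unbounded on $|t|\le 1/4$. The Brody--Zalcman lemma would give a non-constant $\psi:\bC\to Y$ with $\psi^*\omega_Y+dd^c(w\circ\psi)=0$. Then $-w\circ\psi$ is bounded and subharmonic, hence constant. So $\psi^*\omega_Y=0$, a contradiction.
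\end{proof}

\section{Linear relations among Green currents}

Conjugating $X$ by a field automorphism of $\bC$ gives again a projective hyperk\"ahler manifold, by the Beauville--Bogomolov decomposition. This changes neither the hypotheses nor the conclusions of the results in Section 1.

\begin{proposition}\label{linear}
Let $f,g$ be loxodromic with $\Per(f)\cap\Per(g)$ Zariski dense, and put $\Gamma=\langle f,g\rangle$. After conjugating by a field automorphism of $\bC$, the following hold.

(1) The measure $\mu_h$ is the same for all loxodromic $h\in\Gamma$.

(2) If $h_i\in\Gamma$ are loxodromic, $c_i\in\bR$ and $\sum c_i\theta^+_{h_i}=0$, then $\sum c_iT^+_{h_i}=0$.
\end{proposition}

Let $F\subset\bC$ be a finitely generated field over which $X$, $f$, $g$ and all line bundles on $X$ are defined. Write $F$ as a finite extension of the function field of $\bP^b_\bQ$. In the normalization of $\bP^b_\bQ$ in $F$, let $B$ be the preimage of the complement of a hypersurface. We take the hypersurface so large that $B$ is \'etale over $\mathbb G_m^b$, that $X$ spreads out to a smooth projective family $U\to B$ with an action of $\Gamma$, and that $\Pic X$ lifts $\Gamma$-equivariantly to a subgroup of $\Pic U$. Put $D=\dim U=m+b$.

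A {\it model bundle} $\bar N$ is a hermitian $\bQ$-line bundle on a projective arithmetic variety whose generic fibre is a smooth compactification of $U$. We identify it with its pull-backs to higher models. Then intersection numbers of model bundles are defined, and $\Gamma$ acts on them by pull-back. Every model bundle is a difference of nef ones. We write $N$ for the underlying bundle on the generic fibre, $\hgt_{\bar N}$ for the height of closed points of $U$, and $N\le N'$ if $N'-N$ is pseudo-effective. A real number $c$ also denotes the trivial bundle with constant metric and height $c$.

Yuan's theorem (\cite{Yu08} Theorem 2.2) implies that, for nef $\bar P$ and $\bar Q$,
\begin{equation}\label{yuan}
\bar P^{D+1}>(D+1)\bar P^D\cdot\bar Q\quad\Longrightarrow\quad \hgt_{\bar P}\ge\hgt_{\bar Q}\ \text{ on a dense open set}.
\end{equation}
It is stated there for ample bundles; for nef ones, add a small ample bundle to both.

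A sequence of closed points of $U$ is {\it generic} if every proper closed subset contains only finitely many of its terms. The next lemma is a form of the variational principle of \cite{Yu08}. Similar forms on quasi-projective varieties appear in \cite{Ku21} and \cite{YZ21}.

\begin{lemma}\label{equi}
Let $\bar H$ be a nef model bundle with $H$ big, and let $(x_k)$ be a generic sequence on which $\hgt_{\bar H}$ is bounded. Let $\bar L_j$ be nef model bundles such that, for some $C>0$,
$$L_j\le CH,\qquad L_j^D\ge 1/C,\qquad \lim_{j}\,\limsup_k\,\hgt_{\bar L_j}(x_k)=0 .$$
Then, for every model bundle $\bar N$, both limits below exist and
$$\lim_k\hgt_{\bar N}(x_k)=\lim_j\frac{\bar L_j^D\cdot\bar N}{L_j^D}.$$
\end{lemma}

\begin{proof}
Since $H$ is big and $(x_k)$ is generic, the height of any model bundle is bounded on $(x_k)$. Write $\bar N=\bar N_1-\bar N_2$ with $\bar N_i$ nef, and put $\bar P_j=\bar L_j+\bar N_1+\bar N_2$. The numbers $P_j^D$ are bounded. Applying \eqref{yuan} to $\bar P_j$ and a large constant, we see that the numbers $\bar P_j^{D+1}$ are bounded too. Thus all arithmetic and geometric intersection numbers of $\bar L_j,\bar N_1,\bar N_2$ are bounded, and so is $a_j=\bar L_j^D\cdot\bar N/L_j^D$.

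Let $a<\limsup a_j$. We claim that $\liminf\hgt_{\bar N}(x_k)\ge a$. Adding a non-negative constant to $\bar N_1$ or $\bar N_2$, we may assume $a=0$. For rational $0<t\le1$,
$$(\bar L_j+t\bar N_1)^{D+1}-(D+1)(\bar L_j+t\bar N_1)^D\cdot t\bar N_2\ \ge\ (D+1)\,t\,a_jL_j^D-C't^2 ,$$
with $C'$ independent of $j$ and $t$. For a fixed small $t$, this is positive for infinitely many $j$. For these $j$, \eqref{yuan} gives $\hgt_{\bar L_j}(x_k)+t\hgt_{\bar N}(x_k)\ge0$ for large $k$. The claim follows by letting $j\to\infty$. Applying it to $\bar N$ and to $-\bar N$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{linear}]
Fix an ample hermitian line bundle $\bar H$ on some model. Shrinking $B$, we may assume that $H|_U$ lies in the chosen lift of $\Pic X$. Let $\Sigma$ be the set of closed points of $U$ lying over torsion points of $\mathbb G_m^b$.

Give $\mathcal O(1)$ on $\bP^b$ the Fubini--Study metric, and let $[2^j]$ be the map raising the coordinates to the power $2^j$. Let $\bar R_j$ be the pull-back to $U$ of $2^{-j}[2^j]^*\mathcal O(1)$. These model bundles are nef and $\Gamma$-invariant, and they have the same underlying bundle $R$. Their heights tend to $0$ uniformly on $\Sigma$. Their curvature forms converge, with locally uniform convergence of potentials, to the pull-back of a current $\omega_0$ on $B(\bC)$. The measure $\omega_0^b$ is the pull-back of the Haar measure of $(S^1)^b$.

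The components of ${\rm Fix}(f^l)\cap{\rm Fix}(g^l)\subset U$ that dominate $B$, for all $l\ge1$, have Zariski dense union. The set $\Sigma$ is dense in each of them. So there is a generic sequence $(x_k)$ in $\Sigma$ consisting of points periodic under both $f$ and $g$.

\medskip
{\it Step 1: two bounds.} Let $h\in\Gamma$ be loxodromic. Choose real combinations $\bar\Theta^\pm$ of model bundles that extend the lifts of $\theta^\pm_h$ to $U$. Then $h^*\bar\Theta^\pm-\lambda_h^{\pm1}\bar\Theta^\pm$ is a combination of model bundles that are trivial on $U$. Such a bundle is given by a divisor lying over the removed hypersurface. Hence it lies between $-CR$ and $CR$ for some $C$, and its height is bounded on $\Sigma$.

As $\theta^+_h+\theta_h^-$ is big, the class $C(\Theta^++\Theta^-)+C'R-H$ is big for suitable $C,C'>0$. Pulling back by $h^j$ and summing geometric series, we obtain
\begin{equation}\label{degbound}
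(h^j)^*H\le C_h\lambda_h^jH\qquad(j\ge0).
\end{equation}

Next, $\hgt_{\bar\Theta^\pm}\circ h-\lambda_h^{\pm1}\hgt_{\bar\Theta^\pm}$ is bounded on $\Sigma$. Taking the maximum of $|\hgt_{\bar\Theta^\pm}|$ along a periodic orbit, we see that $\hgt_{\bar\Theta^\pm}$ is bounded on the $h$-periodic points of $\Sigma$. By the bigness above, $\hgt_{\bar H}$ is bounded on these points outside a proper closed subset. For fixed $j$, the sequence $(f^jx_k)_k$ is generic. Therefore
\begin{equation}\label{htbound}
\sup_{j\in\bZ}\,\limsup_k\,\hgt_{\bar H}(f^jx_k)<\infty ,
\end{equation}
and the same holds for $g$.

\medskip
{\it Step 2: an invariant functional.} Take rational $\epsilon_j$ with $\epsilon_j\lambda_f^j\to1$, and put
$$\bar L_j=\epsilon_j\big((f^j)^*\bar H+(f^{-j})^*\bar H\big)+\bar R_j .$$
The classes of $L_j$ on $X$ converge to a big class, so $L_j^D$ is bounded below. By \eqref{degbound} and \eqref{htbound}, Lemma \ref{equi} applies with these $\bar L_j$ both to $(x_k)$ and to $(fx_k)$. Hence
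$$\ell(\bar N):=\lim_k\hgt_{\bar N}(x_k)$$
exists for every model bundle $\bar N$, and $\ell(f^*\bar N)=\ell(\bar N)$. The same argument applies to $g$. Thus $\ell$ is {\it invariant under the whole group $\Gamma$}.

\medskip
{\it Step 3: Monge--Amp\`ere measures.} Let $h_i\in\Gamma$ be finitely many loxodromic elements, and let $a_i>0$ be such that $\xi=\sum a_i\theta^+_{h_i}$ is big. Choose rational $\epsilon_{ij}>0$ such that $\epsilon_{ij}(h_i^j)^*H\to a_i\theta^+_{h_i}$ in $NS(X)_\bR$. For an integer $t\ge1$, put
$$\bar L_j=\bar M_j+t\bar R_j,\qquad \bar M_j=\sum_i\epsilon_{ij}(h_i^j)^*\bar H .$$
By Step 2, $\ell(\bar M_j)=\sum_i\epsilon_{ij}\,\ell(\bar H)\to0$. So Lemma \ref{equi} applies to these $\bar L_j$ as well.

The curvature forms of $\bar M_j$ converge on $U(\bC)$ to a current $\mathbf T$, with locally uniform convergence of potentials. To see this, choose curvature forms $\eta(v)$ on $U(\bC)$ depending linearly on $v\in NS(X)_\bR$. For $h\in\Gamma$ we have $h^*\eta(v)=\eta(h^*v)+dd^c\varphi_v$, with $\varphi_v$ smooth and linear in $v$. Hence
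$$(h^j)^*\eta(v)=\eta((h^j)^*v)+dd^c\sum_{l<j}\varphi_{(h^{j-1-l})^*v}\circ h^l .$$
If $h$ is loxodromic, the sum divided by $\lambda_h^j$ converges uniformly over compact subsets of $B(\bC)$. On a fibre $X_s$, the current $\mathbf T$ restricts to the combination $T_s=\sum a_iT^+_{h_i}$ of the Green currents of that fibre.

Let $\psi$ be a smooth compactly supported function on $U(\bC)$, invariant under complex conjugation. Apply Lemma \ref{equi} to the trivial bundle $\bar N$ with metric $e^{-\psi}$. Let $j\to\infty$, and then $t\to\infty$. Comparing the coefficients of $t^b$ in the numerator and the denominator, we get
$$\ell(\bar N)\int_{B(\bC)}\omega_0^b=\int_{B(\bC)}\Big(\frac1{\xi^m}\int_{X_s}\psi\,T_s^m\Big)\,\omega_0^b(s).$$
The left side does not depend on the $h_i$ or the $a_i$. It suffices to consider countably many $\psi$ and, by continuity, rational $a_i$. So for $\omega_0^b$-almost every $s$, the measure $T_s^m/\xi^m$ is the same for all these combinations.

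Almost every $s$ lies over the generic point of $B$, and then $X_s$ is a conjugate of $X$. We replace $X$ by such a fibre. Assertion (1) follows. For (2), consider the currents
$$T_f^++T_f^-+\sum_{c_i>0}c_iT^+_{h_i}\qquad\text{and}\qquad T_f^++T_f^-+\sum_{c_i<0}|c_i|T^+_{h_i} .$$
They are positive, have bounded potentials, lie in the same big class and have the same $m$-th power. Two such currents are equal, by \cite{BEGZ10} Theorem A.
\end{proof}

\section{Lyapunov exponents}

\begin{proposition}\label{exponent}
Let $\Gamma\subset\Aut X$ be a non-elementary group satisfying (1) and (2) of Proposition \ref{linear}. Then $\chi_f=\frac12\log\lambda_f$ for every loxodromic $f\in\Gamma$.
\end{proposition}

For a loxodromic $f$, put $s_f=\log\lambda_f/\chi_f\le2$. This number is unchanged by conjugation and by inversion. We shall see that it limits the regularity of the potential of $T_f^+$ at a typical point, while the regularity is better in the directions of slower growth.

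Fix $x\in X$ and use the chart at $x$. For a test function $\psi$ on $\bC^m$, put $\psi_r(z)=r^{-2m}\psi(z/r)$. We say that a distribution $W$ is $O(r^c)$ at $x$ if $\langle W,\psi_r\rangle=O(r^c)$ as $r\to0$, for every $\psi$. For a current, this is understood coefficientwise.

If $W=O(r^c)$, then its first derivatives are $O(r^{c-1})$. {\it The converse holds when $c<0$.} This follows by integrating the identity
\begin{equation}\label{descend}
\frac{d}{dr}\langle W,\psi_r\rangle=\sum_{i=1}^{2m}\langle\partial_iW,(t_i\psi)_r\rangle ,
\end{equation}
in which the $t_i$ are real coordinates.

\begin{lemma}\label{lower}
For $\mu_f$-almost every $x$, the following holds. If $a>0$ and $T_f^+=O(r^{a-2})$ at $x$, then $a\le s_f$.
\end{lemma}

\begin{proof}
By \eqref{jensen}, the spherical means of $\rho_x$ are $O(r^a)$. As $\rho_x$ is non-negative and subharmonic, $\rho_x(v)=O(|v|^a)$. By Lemma \ref{disc}, the $\omega_Y$-norm of $Df^j(x)$ is $O(\lambda^{j/a})$. Almost every orbit returns infinitely often to some compact subset of $X\setminus Z$. Hence $\chi_f\le(\log\lambda)/a$.
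\end{proof}

Let $K_f(x)\subset T_xX$ be the subspace of vectors whose exponential growth rate under $Df^j$, as $j\to+\infty$, is less than $\chi_f$. It contains the stable space. Hence
\begin{equation}\label{span}
K_f(x)+K_{f^{-1}}(x)=T_xX\qquad\text{for $\mu_f$-almost every $x$.}
\end{equation}
For $v\in T_xX=\bC^m$, let $\partial_v$ be the real directional derivative in the chart.

\begin{lemma}\label{gain}
Assume $s_f<2$. There is $a\in(s_f,2)$, depending only on the conjugacy class of $f$, such that $\partial_vT_f^+=O(r^{a-3})$ at $x$ for $\mu_f$-almost every $x$ and all $v\in K_f(x)$.
\end{lemma}

\begin{proof}
Write $\chi=\chi_f$, and let $\chi'\in[0,\chi)$ be an upper bound for the exponents different from $\chi$. Let $\alpha\in(0,1]$ be a H\"older exponent of the function $u$ in \eqref{green}. We show that any $a$ with
$$s_f<a<\min\{2,\ s_f+\alpha(1-\chi'/\chi)\}$$
works. Fix a small $\varepsilon>0$. By Oseledets' theorem, for almost every $x$ there is $C$ such that
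$$\|Df^l(f^ix)\|\le Ce^{\varepsilon i}e^{(\chi+\varepsilon)l},\qquad |Df^i(x)v|\le Ce^{(\chi'+\varepsilon)i}$$
for all $i,l\ge0$ and all unit vectors $v\in K_f(x)$. Fix such $x$ and $v$. Let $F_i$ be $f^i$ read in the charts at $x$ and $f^ix$. For small $r$, put $j=\lfloor\log(1/r)/(\chi+3\varepsilon)\rfloor$.

We claim that, for $|z|\le r$ and $i\le j$,
\begin{equation}\label{distort}
|F_i(z)|\le2Ce^{(\chi+\varepsilon)i}r,\qquad |DF_i(z)v|\le2Ce^{(\chi'+\varepsilon)i}.
\end{equation}
Assume this for all indices less than $i$. In our charts, $f$ has uniformly bounded second derivatives. Summing the errors made at each step, we get
\begin{align}
|F_i(z)-DF_i(0)z|&\lesssim\sum_{l<i}e^{\varepsilon l}e^{(\chi+\varepsilon)(i-l)}|F_l(z)|^2\lesssim e^{(2\chi+3\varepsilon)i}r^2,\notag\\
|DF_i(z)v-DF_i(0)v|&\lesssim\sum_{l<i}e^{\varepsilon l}e^{(\chi+\varepsilon)(i-l)}|F_l(z)|\,|DF_l(z)v|\lesssim e^{(\chi+\chi'+3\varepsilon)i}r.\label{distort2}
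\end{align}
Since $e^{(\chi+2\varepsilon)j}r\to0$ as $r\to0$, this proves \eqref{distort} by induction.

Put $\delta=e^{(\chi'+\varepsilon)j}r\le1$, and write
$$u=u_1+u_2,\qquad u_1=\sum_{i<j}\lambda^{-i}\varphi\circ f^i,\qquad u_2=\lambda^{-j}u\circ f^j .$$
Let $w$ be any direction. By scaling, it is enough to use test functions $\psi$ supported in the unit ball. By \eqref{distort} and \eqref{distort2}, on $|z|\le r$ the function $\partial_v(\varphi\circ f^i)$ differs from its value at $0$ by $O(e^{(\chi+\chi'+3\varepsilon)i}r)$. Hence
$$|\langle\partial_w\partial_vu_1,\psi_r\rangle|\lesssim\sum_{i<j}\lambda^{-i}e^{(\chi+\chi'+3\varepsilon)i}\lesssim j\,(1+\lambda^{-j}\delta r^{-2}).$$
By \eqref{distort}, the oscillation of $u_2$ on any segment parallel to $v$ in this ball is $O(\lambda^{-j}\delta^\alpha)$. So $u_2$ is that close to a function killed by $\partial_v$, and
$$|\langle\partial_w\partial_vu_2,\psi_r\rangle|\lesssim\lambda^{-j}\delta^\alpha r^{-2}.$$
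Finally, $\lambda^{-j}\delta^\alpha$ is comparable to a power of $r$ whose exponent tends to $s_f+\alpha(1-\chi'/\chi)$ as $\varepsilon\to0$. Thus $\partial_w\partial_vu=O(r^{a-2})$ if $\varepsilon$ is small enough. One more differentiation gives the lemma.
\end{proof}

We now differentiate a linear relation once for each of its terms, as in Abel's method for the functional equations of web geometry.

\begin{proof}[Proof of Proposition \ref{exponent}]
Suppose that $s_f<2$. Since $\Gamma$ is non-elementary, it does not preserve the pair of lines $\bR\theta_f^\pm$. So some conjugate $h$ of $f$ in $\Gamma$ shares no iterate with $f$. Put $f_i=h^{-i}fh^i$. For each sign, the lines $\bR\theta^\pm_{f_i}=\bR(h^i)^*\theta_f^\pm$ converge to $\bR\theta_h^+$ as $i\to+\infty$.

Choose $a\in(s_f,2)$ that works in Lemma \ref{gain} for both $f$ and $f^{-1}$. By (1), we can choose one point $x$ at which Lemma \ref{lower} holds for $h$, and at which \eqref{span} and Lemma \ref{gain} hold for all $f_i^{\pm1}$.

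Consider the ring of differential operators with constant complex coefficients in the chart at $x$. It is the ring of polynomial functions on ${\rm Hom}_\bR(T_xX,\bC)$. The homogeneous operators $P$ such that
$$PT_h^+=O(r^{a-2-\deg P})\quad\text{at }x$$
are the homogeneous elements of a graded ideal $I$. We claim that $I$ has no zero $p\ne0$.

Let $p\ne0$. By \eqref{span}, there are a sign $\pm$ and infinitely many $i>0$ for which some $v_i\in K_{f_i^{\pm1}}(x)$ has $p(v_i)\ne0$. The span of the corresponding classes $\theta^\pm_{f_i}$ is closed, so it contains $\theta_h^+$. By (2),
$$T_h^+=\sum_{i\in S}c_iT^\pm_{f_i}$$
for a finite set $S$ of these indices. Let $P=\prod_{i\in S}\partial_{v_i}$. For each term of the sum, one factor of $P$ is covered by Lemma \ref{gain}, and each other factor costs one power of $r$. Hence $P\in I$. As $P(p)\ne0$, the claim follows.

By the Nullstellensatz, $I$ contains all homogeneous operators of some degree $l$. So all derivatives of $T_h^+$ of order $l$ are $O(r^{a-2-l})$. Since $a-2<0$, we may apply \eqref{descend} $l$ times, and we obtain $T_h^+=O(r^{a-2})$. Lemma \ref{lower} now gives $a\le s_h=s_f$, a contradiction.
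\end{proof}

\section{From minimal exponents to the volume}

Theorem \ref{jang} requires the equality $\mu_f=\vol$; absolute continuity is not enough to apply it. We obtain this equality by a renormalization argument, in the spirit of those used for surfaces by Cantat--Dupont \cite{CDu20} and Filip--Tosatti \cite{FT21}.

\begin{proposition}\label{volume}
If $f$ is loxodromic and $\chi_f=\frac12\log\lambda_f$, then $\mu_f=\vol$.
\end{proposition}

\begin{proof}
Write $\mu=\mu_f$. All its exponents are $\pm\frac12\log\lambda$. By Theorem \ref{oguiso}, its entropy $n\log\lambda$ is the sum of the positive real exponents, both for $f$ and for $f^{-1}$. A measure with this property and without zero exponents is absolutely continuous (\cite{Le84}, \cite{LY85}). So $\mu\ll\vol$. Let $E^u$ and $E^s$ be the unstable and stable bundles, both of complex rank $n$.

\medskip
{\it Step 1: an upper bound for the derivative.} Let $Q^\pm$ be the densities of the absolutely continuous parts of $T_f^\pm$. They are semipositive hermitian forms, defined $\mu$-almost everywhere, and $f^*Q^\pm=\lambda^{\pm1}Q^\pm$. We regard $Q^+_x$ as the quadratic function on $\bC^m$ whose $dd^c$ is the density at $x$.

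Let $x$ be a Lebesgue point of $T_f^+$. The functions $v\mapsto r^{-2}\rho_x(rv)$ are non-negative, plurisubharmonic and invariant under $v\mapsto e^{it}v$. As $r\to0$, their $dd^c$ converge to $dd^cQ_x^+$, and by \eqref{jensen} their spherical means converge to those of $Q^+_x$. A pluriharmonic function with this invariance is constant. So these functions converge to $Q_x^+$ in $L^1_{\rm loc}$, and Hartogs' lemma gives
\begin{equation}\label{quad}
\rho_x(v)\le Q_x^+(v)+o(|v|^2).
\end{equation}
Put $C_2=C_1^2/\varepsilon_1$. By Lemma \ref{disc}, for every $\varepsilon>0$, all $j\ge j(x,\varepsilon)$ and all $v\in T_xX$,
\begin{equation}\label{upper}
|Df^j(x)v|^2_{\omega_Y}\le C_2\lambda^j\big(Q^+_x(v)+\varepsilon|v|^2\big).
\end{equation}

\medskip
{\it Step 2: an invariant metric.} We claim that $|v|^2_{\omega_Y}\le C_2Q^+_y(v)$ for $\mu$-almost every $y$ and all $v\in E^u(y)$. Otherwise there are $\varepsilon_0>0$ and a set $M$ of positive measure, relatively compact in $X\setminus Z$, such that each $y\in M$ has a unit vector $v_y\in E^u(y)$ with
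$$|v_y|^2_{\omega_Y}\ge C_2Q_y^+(v_y)+\varepsilon_0 .$$

We use Atkinson's theorem \cite{At76}: for an integrable function of mean zero over an ergodic system, almost every point of a set returns to that set infinitely often with Birkhoff sum in $[-1,1]$. We apply it to $\log|\det Df|_{E^u}|^2-n\log\lambda$. For almost every $x\in M$, it gives infinitely many $j$ such that $y=f^jx\in M$ and $|\det Df^j|_{E^u(x)}|\asymp\lambda^{nj/2}$.

For these $j$, \eqref{upper} gives $\|Df^j(x)\|=O(\lambda^{j/2})$. Hence all $n$ singular values of $Df^j|_{E^u(x)}$ are comparable to $\lambda^{j/2}$. So $v=Df^{-j}(y)v_y$ satisfies $|v|^2\le C(x)\lambda^{-j}$, and \eqref{upper} becomes
$$|v_y|^2_{\omega_Y}\le C_2Q^+_y(v_y)+C_2C(x)\varepsilon .$$
This is a contradiction for small $\varepsilon$, and the claim is proved. The same argument for $f^{-1}$ bounds $\omega_Y$ by a constant multiple of $Q^-$ on $E^s$.

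Let $\tau$ be the orthogonal sum of $Q^+|_{E^u}$ and $Q^-|_{E^s}$. It is a measurable hermitian metric, bounded below by a constant multiple of $\omega_Y$. The map $Df$ multiplies $\tau$-lengths by $\lambda^{1/2}$ on $E^u$ and by $\lambda^{-1/2}$ on $E^s$. So the ratio $\tau^m/\vol$ is $f$-invariant, hence $\mu$-almost everywhere constant. It follows that {\it on each compact subset of $X\setminus Z$, the metrics $\tau$ and $\omega$ are uniformly equivalent $\mu$-almost everywhere}.

\medskip
{\it Step 3: the support $J$ of $\mu$ is $X$.} Suppose not. Since $X\setminus Z$ is connected and meets $J$, there is an open coordinate ball $\Omega$, relatively compact in $X\setminus Z$ and disjoint from $J$, with a point $y\in J\cap\partial\Omega$. Choose $\mu$-typical points $y_i\to y$ such that $E^u(y_i)$ and $E^s(y_i)$ converge to subspaces $V^u$ and $V^s$. By Step 2, $V^u\oplus V^s=T_yX$.

By \eqref{quad} and Egorov's theorem, there is a set $M'$ of positive $\mu$-measure on which the following hold uniformly: $\rho_x(v)=O(|v|^2)$, the metric $\tau$ is equivalent to $\omega$, and $J$ has Lebesgue density one at $x$. Choose $j_i\to\infty$ with $x_i=f^{-j_i}y_i\in M'$, and put
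$$\Psi_i(v)=f^{j_i}(x_i+\lambda^{-j_i/2}v).$$
By Lemma \ref{disc}, the radial derivatives of the $\Psi_i$ are uniformly bounded for $\omega_Y$ on a fixed ball around $0$. As $\Psi_i(0)\to y\notin Z$, the $\Psi_i$ map a smaller fixed ball into a chart at $y$. A subsequence therefore converges there to a holomorphic map $\Psi$ with $\Psi(0)=y$.

By the density property and the invariance of $J$, the image of $\Psi$ lies in $J$. So it avoids $\Omega$, and the image of $D\Psi(0)$ is tangent to $\partial\Omega$. On the other hand, $D\Psi_i(0)$ is a $\tau$-isometry from $E^u(x_i)$ onto $E^u(y_i)$. So the image of $D\Psi(0)$ contains $V^u$. Thus $V^u$ is tangent to $\partial\Omega$. The same argument for $f^{-1}$ shows that $V^s$ is tangent to $\partial\Omega$. This contradicts $V^u\oplus V^s=T_yX$.

\medskip
{\it Step 4: conclusion.} Let $O$ be a relatively compact open subset of $X\setminus Z$. By Step 2, for $\mu$-almost every $x\in O\cap f^{-j}(O)$, the map $Df^j(x)$ has $n$ singular values comparable to $\lambda^{j/2}$ and $n$ comparable to $\lambda^{-j/2}$. The constants depend only on $O$. By Step 3 and continuity, this holds for every $x\in O\cap f^{-j}(O)$.

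By Poincar\'e recurrence, the exponents of $\vol$ are therefore $\pm\frac12\log\lambda$ almost everywhere. Pesin's formula \cite{Pe77} shows that $\vol$ has entropy $n\log\lambda$. Hence $\vol=\mu$.
\end{proof}

\section{Proof of Theorem \ref{main} and of its corollaries}

We begin with some remarks on a Kummer structure $\phi:X\dashrightarrow A/G$ for a loxodromic $h$. Dividing $A$ by the translations in $G$, we may assume that $G$ contains none. The pull-back of $\sigma$ to $A$ is a constant symplectic form. Hence $G$ acts freely in codimension one, and $\phi^{-1}$ contracts no divisor.

Dynamical degrees are invariant under generically finite semi-conjugacy \cite{DN11}. So Theorem \ref{oguiso} shows that the linear part of a lift of $h$ has only eigenvalues of modulus $\lambda_h^{\pm1/2}$. No power of such a linear map preserves a non-zero semipositive hermitian form. Thus the lift has no periodic effective divisor. Consequently, {\it $\phi$ contracts exactly the $h$-periodic prime divisors of $X$}.

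Let $\sD(h)$ be the set of $h$-periodic prime divisors. For surfaces, the next lemma is due to Cantat and Dujardin \cite{CD24}.

\begin{lemma}\label{divisors}
A non-elementary group $\Gamma$ contains a loxodromic $h$ such that $\sD(h)$ is $\Gamma$-invariant.
\end{lemma}

\begin{proof}
Write a big class $\xi_0$ as the sum of an ample class and an effective divisor $E$. If $\xi$ is close to $\xi_0$, then $\xi-E$ is ample. So $q(\xi,\Delta)>0$ for every prime divisor $\Delta$ that is not a component of $E$.

Let $h$ be loxodromic. Since $\lambda_h^{-1}$ is a Galois conjugate of $\lambda_h$, a divisor is orthogonal to $\theta_h^+$ if and only if it is orthogonal to $\theta_h^-$. By the previous paragraph, only finitely many prime divisors have this property. They are permuted by $h$, and they include the periodic ones. So they form the set $\sD(h)$.

Choose a loxodromic $h\in\Gamma$ with $\sD(h)$ of minimal cardinality. Let $k$ be a conjugate of $h$ in $\Gamma$. We must show that $\sD(k)=\sD(h)$, and we may assume that $h$ and $k$ share no iterate. For large $l$, the element $h^lk^l$ is loxodromic, and its two isotropic eigenlines converge to $\bR\theta_k^+$ and $\bR\theta_h^-$. As $\theta_k^++\theta_h^-$ is big, the sets $\sD(h^lk^l)$ lie in a fixed finite set. Passing to the limit, we get $\sD(h^lk^l)\subset\sD(h)\cap\sD(k)$ for large $l$. By minimality, $\sD(h)=\sD(k)$.
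\end{proof}

\begin{lemma}\label{group}
Let $\Gamma$ be non-elementary, and assume that $\langle h\rangle$ is a Kummer group for every loxodromic $h\in\Gamma$. Then $\Gamma$ is a Kummer group.
\end{lemma}

\begin{proof}
Take $h$ as in Lemma \ref{divisors}, with Kummer structure $\phi:X\dashrightarrow A/G$. The divisors contracted by $\phi$ are permuted by $\Gamma$. So each $\gamma\in\Gamma$ induces a birational self-map of $A/G$ that is an isomorphism in codimension one.

The locus over which $G$ acts freely has a complement of codimension at least two. Its fundamental group is a crystallographic group with translation lattice $\pi_1(A)$, and it does not change when we remove a further subset of codimension two. By Bieberbach's theorem, the automorphism of this group induced by $\gamma$ preserves $\pi_1(A)$. So $\gamma$ lifts to a birational self-map of $A$ normalizing $G$. Such a map is an affine automorphism.
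\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume that $\Per(f)\cap\Per(g)$ is Zariski dense and that $f,g$ share no iterate. Conjugate $X$ as in Proposition \ref{linear}. By Propositions \ref{exponent} and \ref{volume}, $\mu_h=\vol$ for every loxodromic $h\in\langle f,g\rangle$. By Theorem \ref{jang} and Lemma \ref{group}, $\langle f,g\rangle$ is a Kummer group.

Conversely, if $f$ and $g$ share an iterate, then $\Per(f)=\Per(g)$. By Theorem \ref{oguiso}, one dynamical degree of $f$ is strictly larger than all the others. The periodic points of such a map are Zariski dense, by Xie \cite{Xi24}.

Finally, let $\langle f,g\rangle$ be a Kummer group. The finite group $G$ acts affinely on the $\bQ$-vector space $A/A_{\rm tors}$, so it has a fixed point. This point is unique, because $X$ has no holomorphic $1$-form and hence the linear parts of the elements of $G$ add up to zero. Choose the origin of $A$ above this point. Then the lifts of $f$ and $g$ have torsion translation parts. Their linear parts have no root of unity as an eigenvalue. So each lift has $A_{\rm tors}$ as its set of periodic points. Therefore $\Per(f)$ and $\Per(g)$ are equal and dense in the largest open set on which $\phi$ is an isomorphism.
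\end{proof}

Let us prove Corollary \ref{nodiv}. If $\langle f,g\rangle$ were a Kummer group, then $\phi$ would be an isomorphism in codimension one. This is impossible, since $X$ is simply connected while the free locus of $A/G$ has infinite fundamental group.

For Corollary \ref{orbits}, let $h$ be a loxodromic element of the group. The group contains another loxodromic element sharing no iterate with $h$, so $\langle h\rangle$ is a Kummer group by Theorem \ref{main}. We conclude by Lemma \ref{group}.

\section{Two examples}

\noindent
{\it Example 1.} Let $E$ be an elliptic curve, and let $X$ be the generalized Kummer manifold of dimension $2n$ of $E\times E$. It is birational to $A/\mathfrak S_{n+1}$, where $A$ is the kernel of the sum map $(E\times E)^{n+1}\to E\times E$. The natural action of ${\rm SL}(2,\bZ)$ gives a non-elementary Kummer group. So the second case of Theorem \ref{main} occurs in every even dimension.

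\medskip
\noindent
{\it Example 2.} Let $L$ be an even lattice of signature $(1,2)$. Let $X$ be of $K3^{[n]}$ type with $NS(X)\simeq L(N)$, the lattice $L$ with its form multiplied by $N$. For large $N$, this lattice has no vector of small negative square. Then the ample cone is the positive cone, and $\Aut X$ has finite index image in $O(NS(X))$ (see \cite{AV17}). Every prime divisor has non-negative square, so no loxodromic automorphism has a periodic prime divisor. By Corollary \ref{nodiv}, two loxodromic automorphisms of $X$ either share an iterate or have all their common periodic points in a proper subvariety. If $L$ is anisotropic, then $\Aut X$ contains no parabolic element.

\end{document}
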